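\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Nb}{\overline N}
\newcommand{\co}{\chi^{\mathrm{orb}}}
\newcommand{\ct}{\chi^{\mathrm{top}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gl}{\operatorname{gl}}

\begin{document}

\title{Gaussian means and the topology of compactified\\ moduli spaces in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We write the sum over the strata of the Deligne--Mumford space $\Mb_{g,n}$ as a Gaussian
mean and evaluate it in large genus. For fixed $n$, both the orbifold and the ordinary Euler
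characteristic of $\Mb_{g,n}$ are asymptotic to $e^{-2\pi^2}$ times the Harer--Zagier number.
For the orbifold Euler characteristic we obtain asymptotics uniform in $n\le g/2$. This
disproves the Do--Norbury positivity conjecture for the discrete volumes of $\Mb_{g,n}$: it
fails for all large $g$ and all $1\le n\le g/2$. As an application, we show that
$\dim H^k(\Mb_g)\ge(ck)^{2k/3}$ for all large $k\le 3g-3$, and that almost all of this
cohomology is nontautological when $k$ is proportional to $g$.
\end{abstract}

\section{Introduction}

Harer and Zagier \cite{HZ} and Penner \cite{Pen} used the Gaussian matrix model to compute the
orbifold Euler characteristic $\chi_{g,n}$ of the moduli space $\M_{g,n}$ of smooth curves. It
has sign $(-1)^{g+n+1}$ and size $g^{2g+o(g)}$ for fixed $n$, and the ordinary Euler
characteristic has the same asymptotics. For the compactification $\Mb_{g,n}$, exact formulas
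for the orbifold Euler characteristic $\co$ and the ordinary one $\ct$ follow from the work of
Getzler and Kapranov \cite{GK} and of Bini and Harer \cite{BH}. Recursions were found in
\cite{DN,WZ}, and recent work on these invariants and their refinements includes
\cite{BCPS,Cot,PW}. The formulas are sums of large terms of both signs. To our knowledge,
neither the size nor the sign of the result has been determined in large genus.

The sign matters for the \emph{discrete volumes} of moduli spaces. Norbury \cite{No1} counted
lattice points in $\M_{g,n}$ and obtained quasi-polynomials $N_{g,n}(P_1,\dots,P_n)$ with
constant term $\chi_{g,n}$. Do and Norbury \cite{DN} extended the count to $\Mb_{g,n}$. Their
quasi-polynomials $\Nb_{g,n}$ have $\psi$-class intersection numbers as top coefficients and
$\co(\Mb_{g,n})$ as constant term. The computed examples have positive coefficients. The
resulting \emph{positivity conjecture} (see \cite{DN,CDM}) states that no coefficient of any
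$\Nb_{g,n}$ is negative.

Our method resembles the treatment of the open discrete volumes by Andersen, Chekhov, Norbury,
and Penner \cite{ACNP}. They sum up the planar parts of a diagram, which leaves finitely many
\emph{shapes} in each genus, and they generate the remaining sum over graphs by the exponential
of a second-order differential operator. In their setting the numbers $\chi_{g,n}$ are the
primary correlators attached to the number of eigenvalues of the Gaussian model. Both steps
have analogues for stable curves. Rational tails and chains replace the planar parts, the
operator becomes a Gaussian mean over the number of eigenvalues, and shapes bound the
contribution of automorphisms. The Bernoulli numbers then turn the integrand into a cosine, and
we obtain, for fixed $n$,
\begin{equation}\label{main}
\co(\Mb_{g,n})\ \sim\ \ct(\Mb_{g,n})\ \sim\ e^{-2\pi^2}\chi_{g,n}\ \sim\
(-1)^{g+n+1}\,\frac{2\,e^{-2\pi^2}\,(2g-2+n)!}{(2\pi)^{2g}} .
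\end{equation}
In particular, the Euler characteristic of $\Mb_g$ is negative for all large even $g$, and the
positivity conjecture is false.

Formula \eqref{main} also gives information on individual cohomology groups. The odd cohomology
of $\Mb_{g,n}$ vanishes in degrees up to $9$ \cite{BFP}. In large genus there are odd classes
\cite{Pik} and nontautological algebraic classes \cite{GP,vZ}. These results exhibit particular
classes, whereas the Harer--Zagier numbers do not single out any degree. We prove that
\begin{equation}\label{betti-intro}
\dim H^k(\Mb_g)\ge (ck)^{2k/3}\quad(k_0\le k\le 3g-3),\qquad
\log\dim H^{3g-3}(\Mb_g)=2g\log g+O(g),
\end{equation}
with absolute constants $c>0$ and $k_0$. The whole tautological ring has dimension at most
$C^gg^g$.

The principle that one large component dominates a factorially divergent sum goes back to
Bender \cite{Ben}. The closest analogues of \eqref{main} known to us concern the moduli space
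of graphs \cite{BV} and the top-weight cohomology of $\M_g$ \cite{Bor}. These papers also
compare ordinary and orbifold Euler characteristics by estimating the terms with automorphisms.

In Sec.~\ref{s:model}, we write both Euler characteristics as Gaussian means and sum up the
genus zero subgraphs.

In Sec.~\ref{s:shapes}, we count shapes and deduce the upper bounds needed later.

In Sec.~\ref{s:large}, we prove \eqref{main} (Theorem~\ref{th:fixed}) and its extension to
growing $n$ (Theorem~\ref{th:uniform}).

In Sec.~\ref{s:volumes}, we disprove the positivity conjecture (Theorem~\ref{th:DN}).

In Sec.~\ref{s:betti}, we prove \eqref{betti-intro} (Theorem~\ref{th:betti}).

Cohomology has rational coefficients throughout. The letter $C$ denotes positive constants that
may change from line to line.

\section{The effective Gaussian model for stable curves}\label{s:model}

\subsection{The orbifold Euler characteristic as a mean}

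We call $j=2h-2+n$ the \emph{level} of the pair $(h,n)$, and we call the pair stable if $j>0$.
For stable pairs, the Harer--Zagier formula reads
\begin{equation}\label{HZ}
\chi_{h,n}=(-1)^n\,\frac{(2h-1)B_{2h}}{(2h)!}\,(2h+n-3)!\,.
\end{equation}
The strata of $\Mb_{g,n}$ are the quotients $\prod_v\M_{g_v,n_v}/\Aut\Gamma$, where $\Gamma$
ranges over the stable graphs of genus $g$ with $n$ labelled legs. The levels of the vertices
of $\Gamma$ add up to the level of $(g,n)$. We put
\begin{equation}\label{Q}
Q_{g,n}(\kappa)=\sum_\Gamma\frac{\kappa^{|E(\Gamma)|}}{|\Aut\Gamma|}\prod_v\chi_{g_v,n_v},
\qquad
U_j(x)=\sum_{2h-2+n=j}\chi_{h,n}\frac{x^n}{n!},
\end{equation}
so that $\co(\Mb_{g,n})=Q_{g,n}(1)$. Let $\xi$ be a standard real Gaussian variable, and let
$\langle\,\cdot\,\rangle$ denote the mean. Wick's theorem gives the following identity of
formal series in $t$ (cf.\ \cite{BH,WZ}):
\begin{equation}\label{wick}
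\sum_{2g-2+n>0}t^{2g-2+n}\,Q_{g,n}(\kappa)\frac{y^n}{n!}
=\log\Bigl\langle\exp\sum_{j\ge1}t^j\,U_j(y+\sqrt\kappa\,\xi)\Bigr\rangle .
\end{equation}

\begin{remark}
For $h\ge2$, the series $\sum_n\chi_{h,n}x^n/n!=\chi_{h,0}(1+x)^{2-2h}$ is the genus-$h$ free
energy of the Gaussian matrix model with normalized number of eigenvalues $1+x$. This number is
the flat coordinate $t_{0,1}$ of \cite{ACNP}. Passing from $\M_{g,n}$ to $\Mb_{g,n}$ therefore
amounts to averaging over it.
\end{remark}

\subsection{Summing up rational tails and chains}

Let $g\ge2$. Forgetting the legs of a stable graph and stabilizing produces a graph without
legs. Conversely, we recover the original graph by inserting chains of genus zero vertices into
the edges, and then attaching legs and genus zero trees to the vertices. These two operations
correspond to the ladders and the rainbows of \cite{ACNP}.

Let $x=x(y)$ be the generating function for a single attachment, that is, a leg or a genus zero
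tree with legs. By \eqref{HZ},
\[
x=y+\sum_{r\ge2}\chi_{0,r+1}\frac{x^r}{r!}=y+(1+x)\log(1+x)-x .
\]
Putting $1+x=e^s$, we rewrite this as
\begin{equation}\label{s}
y=(2-s)e^s-2,\qquad\text{or}\qquad s=y+\sum_{k\ge3}\frac{k-2}{k!}\,s^k .
\end{equation}
The attachments at a vertex of level $j$ multiply its weight by $(1+x)^{-j}=e^{-js}$, because
$\chi_{h,n+1}=(2-2h-n)\chi_{h,n}$. Each vertex of a chain has weight
$\sum_{r\ge1}\chi_{0,r+2}x^r/r!=s$, so each edge acquires the factor $1/(1-s)$. We arrive at the
following statement (for related formulas, see \cite{WZ,Cot}).

\begin{lemma}\label{lm:resum}
For $g\ge2$ and the series $s=s(y)$ defined by \eqref{s},
\begin{equation}\label{resum}
\sum_{n\ge0}\co(\Mb_{g,n})\frac{y^n}{n!}=e^{-(2g-2)s}\,Q_{g,0}\Bigl(\frac1{1-s}\Bigr).
\end{equation}
\end{lemma}

\begin{example}
We have $Q_{2,0}(\kappa)=-\frac1{240}+\frac{13}{288}\kappa-\frac16\kappa^2+\frac5{24}\kappa^3$.
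Then \eqref{resum} gives the known values $\co(\Mb_2)=\frac{119}{1440}$ and
$\co(\Mb_{2,1})=Q_{2,0}'(1)-2Q_{2,0}(1)=\frac{247}{1440}$.
\end{example}

\subsection{The ordinary Euler characteristic as a mean}

For $\tau\in S_n$, let $L_{h,n}(\tau)$ be the alternating sum of the traces of $\tau$ on
$H_c^*(\M_{h,n})$. Let $x_\tau=x_{d_1}x_{d_2}\cdots$, where $d_1,d_2,\dots$ are the cycle
lengths of $\tau$. We put
\[
V_{h,n}=\frac1{n!}\sum_{\tau\in S_n}L_{h,n}(\tau)\,x_\tau,\qquad
V_j=\sum_{2h-2+n=j}V_{h,n},
\]
and we define $\overline V_j$ in the same way from $H^*(\Mb_{h,n})$. Let $\Psi_\ell$ be the
substitution $x_d\mapsto x_{\ell d}$, and set
\begin{equation}\label{W}
W_j=\sum_{\ell\mid j}\frac1\ell\,\Psi_\ell V_{j/\ell},\qquad
\overline W_j=\sum_{\ell\mid j}\frac1\ell\,\Psi_\ell\overline V_{j/\ell}.
\end{equation}

\begin{lemma}[{\cite[Theorem 8.13]{GK}}]\label{lm:GK}
Let $\xi_1,\xi_2,\dots$ be independent real Gaussian variables, where $\xi_d$ has variance $d$
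and has mean $1$ for even $d$ and $0$ for odd $d$. Then
\begin{equation}\label{GK}
\sum_{j\ge1}t^j\,\overline W_j(x_1,x_2,\dots)
=\log\Bigl\langle\exp\sum_{j\ge1}t^j\,W_j(x_1+\xi_1,x_2+\xi_2,\dots)\Bigr\rangle .
\end{equation}
\end{lemma}

This is the Getzler--Kapranov formula applied to $H_c^*(\M_{h,n})$, in the variables
$\hbar=t^2$ and $p_d=t^dx_d$. In these variables their operator is
$\exp\sum_d\bigl(\frac d2\,\partial_{x_d}^2+\partial_{x_{2d}}\bigr)$, which acts on polynomials
as the above mean.

\section{Shapes and upper bounds}\label{s:shapes}

\subsection{Counting shapes}

A \emph{shape} of type $(h,n)$ is a connected fatgraph of genus $h$ with $n\ge1$ faces and with
all valences at least three. If $(h,n)$ has level $j$, a shape has at most $3j$ edges. Shapes
with labelled faces index the cells of an $S_n$-equivariant orbifold cell decomposition of
$\M_{h,n}\times\mathbb R_+^n$ \cite{Har,Pen}. Up to a shift of degree and a twist by the sign
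character, $H_c^*(\M_{h,n})$ is therefore computed by a complex spanned by these shapes. Unless
we say otherwise, the faces of a shape are unlabelled.

\begin{lemma}\label{lm:count}
{\rm(i)} There are at most $100^Eh^{2h}$ rooted connected fatgraphs of genus $h$ with $E$ edges
(with $0^0=1$).

{\rm(ii)} At most $C^jj^h$ shapes of type $(h,n)$ have a nontrivial automorphism.
\end{lemma}

\begin{proof}
(i) Choose a spanning tree $T$, and a spanning tree of the dual graph that does not cross $T$.
Exactly $2h$ edges are used by neither tree. Together with $T$ they form a fatgraph with one
face, and the other edges are noncrossing chords in this face. We walk around $T$ from the root
and record a word of length $2E$ in five letters. Two letters mark the first and second passage
along an edge of $T$. Two mark the opening and closing end of a chord, in the order along the
face. The fifth marks an end of one of the $2h$ edges. This word and a pairing of the $4h$
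occurrences of the fifth letter determine the fatgraph. Since $2h\le E$, the number of
fatgraphs is at most $25^E(4h)^{2h}\le100^Eh^{2h}$.

(ii) Take an automorphism of prime order $\ell$. It acts freely on half-edges, so $\ell\le6j$.
Insert a vertex of a second colour in the middle of each edge. The quotient is a bicoloured
fatgraph with $E'\le6j/\ell$ edges. By the Riemann--Hurwitz formula, its genus $h'$ satisfies
$h'\le j$ and $2h'\le h+1$. The subdivided shape is described by two permutations of its edges,
one for each colour, and both commute with $\mathbb Z/\ell$. They are determined by their
images in the quotient and by $2E'$ elements of $\mathbb Z/\ell$, for which there are at most
$\ell^{12j/\ell}\le2^{12j}$ choices. Summing the bound (i) over $\ell$, $E'$, and $h'$ gives at
most $C^jj^{h+1}$ shapes, and we absorb one factor $j$ into $C^j$.
\end{proof}

\subsection{The contribution of automorphisms}

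Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients of a polynomial. The
next lemma could also be extracted from the explicit formulas of \cite{HZ,Gor}.

\begin{lemma}\label{lm:twisted}
For every stable pair $(h,n)$ of level $j$, we have
$\bigl\|V_{h,n}-\chi_{h,n}\,x_1^n/n!\bigr\|\le C^jj^h$.
\end{lemma}

\begin{proof}
For $n\ge1$, the cell decomposition gives
\[
V_{h,n}=\sum_{G}\frac1{|\Aut G|}\sum_{\sigma\in\Aut G}\pm\,x_\sigma .
\]
Here $G$ ranges over the shapes of type $(h,n)$, the monomial $x_\sigma$ records the action of
$\sigma$ on the faces, and the sign for $\sigma=1$ is $(-1)^{|E(G)|-n}$. The terms with
$\sigma=1$ add up to $\chi_{h,n}x_1^n/n!$. The others are bounded by
Lemma~\ref{lm:count}(ii).

Now let $n=0$, and let $c_d\in S_d$ be a $d$-cycle. The fibre of $\M_{h,d}\to\M_h$ over a curve
$\Sigma$ is the configuration space of $d$ points on $\Sigma$ modulo $\Aut\Sigma$. The
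Lefschetz number of $c_d$ on this fibre is the average, over $\sigma\in\Aut\Sigma$, of the
Euler characteristic of the set of points whose $\sigma$-orbit has exactly $d$ elements. As $d$
varies, these sets partition $\Sigma$, and they are empty for $d>84(h-1)$. Integrating over
$\M_h$ with respect to the Euler characteristic, we obtain
\[
(2-2h)\,\ct(\M_h)=\sum_{d=1}^{84(h-1)}L_{h,d}(c_d).
\]
The coefficient of $x_d$ in $V_{h,d}$ is $L_{h,d}(c_d)/d$. By the case already proved, the
right-hand side equals $\chi_{h,1}+O(C^hh^h)$. It remains to use
$\chi_{h,1}=(2-2h)\chi_{h,0}$.
\end{proof}

\subsection{The total cohomology and its tautological part}

Let $RH^*(\Mb_g)\subset H^*(\Mb_g)$ denote the tautological ring.

\begin{lemma}\label{lm:upper}
{\rm(i)} For $g\ge1$, we have $\dim H^*(\Mb_{g,1})\le(Cg)^{2g}$. For $g\ge2$, the same bound
holds for $\Mb_g$.

{\rm(ii)} For $g\ge2$, we have $\dim RH^k(\Mb_g)\le C^g\,g^{\min(k/2,\,g)}$.
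\end{lemma}

\begin{proof}
(i) Pullback embeds $H^*(\Mb_g)$ in $H^*(\Mb_{g,1})$, so we consider only the latter. Its
dimension is at most the sum of the dimensions of $H_c^*$ of the strata. By the cell
decomposition, this sum is at most the number of isomorphism classes of connected collections
of shapes in which one face is marked and the other faces are paired. Such a collection has
$O(g)$ edges and faces in total.

Choose a spanning tree of the stable graph, rooted at the shape with the marked face. Root
every shape in the face that leads to its parent, or in the marked face. The rooting orders the
faces of each shape, and we list the shapes in depth-first order. The collection is determined
by this list, by the set of faces that lead to children, and by a pairing of the remaining $2b$
faces, where $b=g-\sum_vg_v$. There are at most $C^g$ choices for the genera and the numbers of
edges in the list. By Lemma~\ref{lm:count}(i), each choice contributes at most
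$C^gg^{2\sum g_v}(2g)^b\le(Cg)^{2g}$ collections.

(ii) The tautological ring is spanned by the classes of stable graphs decorated with monomials
in $\psi$- and $\kappa$-classes \cite[Appendix A]{GP}. A stable graph with first Betti number
$b$ is determined by a spanning tree, the genera of the vertices, the distribution of $2b$
further half-edges, and their pairing. There are therefore at most $C^gg^b$ such graphs. Each
has $O(g)$ vertices and half-edges, and hence at most $C^g$ decorations of complex degree at
most $3g-3$. A graph contributing to $RH^k$ has at most $k/2$ edges, so $b\le\min(k/2,g)$.
\end{proof}

\section{The Gaussian means in large genus}\label{s:large}
\subsection{The potential at high levels}

We put
\[
a_j=\frac{2\,j!}{(2\pi)^{j+2}} .
\]
Euler's formula $B_{2h}/(2h)!=(-1)^{h+1}2\zeta(2h)/(2\pi)^{2h}$, which also holds for $h=0$,
turns \eqref{HZ} into
\begin{equation}\label{theta}
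\chi_{h,n}=i^{\,j+n}(2\pi)^n\,a_j\,\theta_{j,n},\qquad
\theta_{j,n}=\zeta(2h)\,\frac{j+1-n}{j},\qquad j=2h-2+n .
\end{equation}
We set $\theta_{j,n}=0$ for $n>j+2$. Then, for all $n\equiv j\pmod 2$,
\begin{equation}\label{theta2}
|\theta_{j,n}|\le4,\qquad|\theta_{j,n}-1|\le C\,\frac{n+1}{j}.
\end{equation}
Indeed, the second bound follows from the first when $n\ge j/2$, and otherwise
$\zeta(2h)=1+O(1/j)$. If every $\theta_{j,n}$ were equal to $1$, then $U_j(x)$ would be exactly
$a_j\cos(2\pi x+\pi j/2)$.

\begin{lemma}\label{lm:potential}
There is an absolute constant $K$ with the following property. Let $X\ge1$, and let
$x_1,x_2,\dots$ be complex numbers with $|x_d|\le dX$. Then both $Y_j=U_j(x_1)$ and
$Y_j=W_j(x_1,x_2,\dots)$ satisfy
\begin{align}
|Y_j|&\le K^jX^2(j+X)^j,\label{crude}\\
\bigl|Y_j-a_j\cos(2\pi x_1+\pi j/2)\bigr|&\le K\,j^{-1}a_j\,e^{KX}.\label{sharp}
\end{align}
\end{lemma}

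\begin{proof}
By \eqref{theta}, we have $|\chi_{h,n}|/n!\le8j^{\,j+2-n}$. Hence
$|U_j(x_1)|\le8(j+X)^{j+2}$, which gives \eqref{crude} for $U_j$. By \eqref{theta2}, the
left-hand side of \eqref{sharp} for $U_j$ is at most $Cj^{-1}a_j\sum_n(n+1)(2\pi X)^n/n!$, as
required.

For $W_j$, we first show that
\begin{equation}\label{diff}
|W_j-U_j(x_1)|\le C^jX^2(\sqrt j+X)^j .
\end{equation}
For $\tau\in S_n$, we have $|\Psi_\ell x_\tau|\le(2\ell X)^n$. Lemma~\ref{lm:twisted}
therefore gives
\[
|V_j-U_j(x_1)|\le C^j\sum_{n\le j+2}(\sqrt j)^{\,j+2-n}(2X)^n\le C^j(\sqrt j+X)^{j+2}.
\]
Now let $j=\ell p$ with $\ell\ge2$. For a pair $(h,n)$ of level $p$, the preceding bounds give
$\|V_{h,n}\|\le C^pp^{\,p+2-n}$. Using $2\ell\le2^\ell$, we find that
\[
|\Psi_\ell V_p|\le C^p(p+2\ell X)^{p+2}\le C^jX^2(p+X)^p\le C^jX^2(\sqrt j+X)^j .
\]
Summing over $\ell$ proves \eqref{diff}, and \eqref{crude} for $W_j$ follows.

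Finally, $(\sqrt j+X)^j\le2^j(j^{j/2}+X^j)$ and $X^j\le j!\,A^{-j}e^{AX}$ for every $A>0$.
Taking $A$ large, we bound the right-hand side of \eqref{diff} by that of \eqref{sharp}.
\end{proof}

\subsection{Dominance of a single vertex}

We use the two elementary inequalities
\begin{equation}\label{elem}
\sum_{\substack{j_1+\dots+j_q=p\\ j_i\ge1}}j_1!\cdots j_q!\le4^{q-1}(p-q+1)!,
\qquad
\frac{(m-u)!}{m!}\le\Bigl(\frac em\Bigr)^u\quad(0\le u\le m).
\end{equation}
The first follows by induction on $q$ from $\sum_{i=1}^{p-1}\binom pi^{-1}\le4/p$. The second
follows from $\binom mu\ge(m/u)^u$ and $u!\ge(u/e)^u$.

\begin{lemma}\label{lm:dominance}
Let $K\ge1$. Let $X\ge1$ and $Y_1,Y_2,\dots$ be random variables such that
\[
\langle e^{X^2/K}\rangle\le K,\qquad|Y_j|\le K^jX^2(j+X)^j,\qquad|Y_j|\le Ka_je^{KX}.
\]
Then
\[
[t^m]\log\Bigl\langle\exp\sum_{j\ge1}t^jY_j\Bigr\rangle=\langle Y_m\rangle+O(a_m/m),
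\]
where the implied constant depends only on $K$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $K$. Put $\varepsilon=(32\pi eK^2)^{-1}$. We call an
index $j$ \emph{small} if $j\le\varepsilon m$ and \emph{large} otherwise. Write
\[
\exp\sum_{j\text{ small}}t^jY_j=\sum_{u\ge0}S_ut^u,\qquad
\exp\sum_{j\text{ large}}t^jY_j=\sum_{p\ge0}T_pt^p .
\]
The coefficient of $t^m$ in the mean is then $Z_m=\sum_{u=0}^m\langle S_uT_{m-u}\rangle$.

Let $1\le u\le m$ and $J=\min(u,\varepsilon m)$. The coefficient $S_u$ is a sum over at most
$2^u$ compositions of $u$ into parts not exceeding $J$. A composition with $r$ parts
contributes at most $K^u(J+X)^uX^{2r}/r!$ in absolute value. Since $r\le u$ and
$u/J\le1/\varepsilon$, we have
\[
\frac{X^{2r}}{r!}\le(4K)^ue^{X^2/4K},\qquad(J+X)^u\le J^ue^{X/\varepsilon}.
\]
Therefore
\[
|S_u|\le(8K^2J)^u\,e^{X/\varepsilon+X^2/4K}.
\]
For $p\le m$, a term of $T_p$ has at most $1/\varepsilon$ factors. The third hypothesis and
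\eqref{elem} give
\[
|T_p|\le Ca_pe^{KX/\varepsilon},\qquad|T_m-Y_m|\le C\,m^{-1}a_me^{KX/\varepsilon}.
\]
By the first hypothesis, all the resulting functions of $X$ have bounded mean. By \eqref{elem},
we also have $a_{m-u}\le(2\pi e/m)^ua_m$. Hence
\[
|Z_m-\langle Y_m\rangle|
\le\frac{Ca_m}m+Ca_m\sum_{u=1}^m\Bigl(\frac12\min\Bigl(\frac u{\varepsilon m},1\Bigr)\Bigr)^u
\le\frac{Ca_m}m+\frac{Ca_m}{\varepsilon m}\sum_{u\ge1}u\,2^{-u}=O(a_m/m).
\]

In particular, $|Z_j|\le Ca_j$ for all $j$. Expanding the logarithm and using \eqref{elem}
again, we see that $[t^m]\log(1+\sum_{j\ge1}Z_jt^j)$ differs from $Z_m$ by at most
\[
(2\pi)^{-m}\sum_{q=2}^mC^q(m-q+1)!\le Ca_m\sum_{q=2}^m(C/m)^{q-1}=O(a_m/m).\qedhere
\]
\end{proof}

\subsection{A fixed number of marked points}

We apply these lemmas to \eqref{wick} with $|y|\le1$ and $|\kappa|\le2$, taking
$X=\max(1,|y+\sqrt\kappa\,\xi|)$. The hypotheses of Lemma~\ref{lm:dominance} hold with one
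value of $K$ for all such $y$ and $\kappa$. Since
\[
\bigl\langle\cos\bigl(2\pi(y+\sqrt\kappa\,\xi)+\phi\bigr)\bigr\rangle
=e^{-2\pi^2\kappa}\cos(2\pi y+\phi),
\]
estimate \eqref{sharp} yields, uniformly in $y$ and $\kappa$,
\begin{equation}\label{cos}
\sum_{2g-2+n=m}Q_{g,n}(\kappa)\frac{y^n}{n!}
=a_m\Bigl(e^{-2\pi^2\kappa}\cos(2\pi y+\pi m/2)+O(1/m)\Bigr).
\end{equation}

\begin{theorem}\label{th:fixed}
For fixed $n\ge0$ and $g\to\infty$,
\[
\co(\Mb_{g,n})=e^{-2\pi^2}\chi_{g,n}\bigl(1+O(1/g)\bigr),\qquad
\ct(\Mb_{g,n})=e^{-2\pi^2}\chi_{g,n}\bigl(1+O(1/g)\bigr).
\]
\end{theorem}

\begin{proof}
Put $\kappa=1$ and $m=2g-2+n$ in \eqref{cos}, and extract the coefficient of $y^n$ by Cauchy's
formula on $|y|=1$. We obtain
\[
\co(\Mb_{g,n})=a_m\bigl(e^{-2\pi^2}i^{\,m+n}(2\pi)^n+O(1/m)\bigr).
\]
By \eqref{theta} and \eqref{theta2}, this is the first formula.

For the second, we use \eqref{GK} at $(x_1,x_2,\dots)=(y,0,0,\dots)$ with $|y|\le1$. Take
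$X=1+\sup_d|\xi_d|/d$. The means of the variables $\xi_d/d$ lie in $[0,1]$ and their variances
are $1/d$. The probability that $X>2+v$ is therefore at most $2\sum_{d\ge1}e^{-dv^2/2}$. Thus
Lemmas~\ref{lm:potential} and~\ref{lm:dominance} apply, and
\[
\overline W_m(y,0,0,\dots)=a_m\bigl(e^{-2\pi^2}\cos(2\pi y+\pi m/2)+O(1/m)\bigr).
\]
In the definition \eqref{W} of $\overline W_m$, the term with $\ell=1$ is
$\sum_{2g-2+n=m}\ct(\Mb_{g,n})y^n/n!$. Each term with $\ell\ge2$ is either zero or equal to
$\ct(\Mb_h)/\ell$ with $2h-2=m/\ell$. By Lemma~\ref{lm:upper}(i), these terms add up to at most
$m(Cm)^{m/2+2}=O(a_m/m)$ in absolute value. We conclude as before.
\end{proof}

\begin{remark}\label{rm:Q}
At $y=0$, formula \eqref{cos} reads
$Q_{g,0}(\kappa)=\chi_{g,0}\bigl(e^{-2\pi^2\kappa}+O(1/g)\bigr)$, uniformly for $|\kappa|\le2$.
The constant comes from the irreducible curves. Those with $k$ nodes contribute
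$\chi_{g-k,2k}/(2^kk!)\sim\chi_{g,0}(-2\pi^2)^k/k!$. The cancellation in this series is severe,
since $e^{-2\pi^2}\approx2.7\cdot10^{-9}$.
\end{remark}

\subsection{A growing number of marked points}

We now combine Remark~\ref{rm:Q} with the resummation formula \eqref{resum}.

\begin{theorem}\label{th:uniform}
Put $M=2g-2$, and let $\lambda\ge0$ be the solution of
$(2e^\lambda-2-\lambda)/(1+\lambda)=n/M$. As $g\to\infty$, uniformly for $0\le n\le g/2$,
\begin{equation}\label{uniform}
\co(\Mb_{g,n})\sim(-1)^n\chi_{g,0}\Bigl(\frac{Me^{\lambda-1}}{1+\lambda}\Bigr)^{n}
\Bigl(1+\frac{n\lambda}{M(1+\lambda)}\Bigr)^{-1/2}
\exp\Bigl(M\lambda-\frac{2\pi^2}{1+\lambda}\Bigr).
\end{equation}
In particular, there is $g_0$ such that $\co(\Mb_{g,n})$ has sign $(-1)^{g+n+1}$ whenever
$g\ge g_0$ and $0\le n\le g/2$.
\end{theorem}

\begin{proof}
It suffices to consider sequences along which $n$ is constant or tends to infinity. For
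constant $n$, we have $\lambda=n/M+O(M^{-2})$. The right-hand side of \eqref{uniform} is then
asymptotic to $(-M)^n\chi_{g,0}e^{-2\pi^2}$, and Theorem~\ref{th:fixed} applies. So let
$n\to\infty$.

By \eqref{s}, we have $s(y)=y+\sum_{k\ge3}s_ky^k$ with $s_k\ge0$. Since
$(2-0.35)e^{0.35}-2>0.34$, iterating \eqref{s} shows that the series converges for
$|y|\le0.34$ and satisfies $|s|\le0.35$ there. From $s'=e^{-s}/(1-s)$ and
$s''=se^{-2s}/(1-s)^3$, we obtain for $0\le r\le1/3$ that $s'(r)\le1.09$, $s''(r)\le0.64$, and
\[
\sum_{k\ge3}k^2s_kr^{k-1}=s'(r)+rs''(r)-1<\tfrac12 .
\]
Put $f(z)=-s(-z)$. Since $1-\cos k\vartheta\le k^2(1-\cos\vartheta)$, it follows that
\begin{equation}\label{decay}
\operatorname{Re}f(re^{i\vartheta})\le f(r)-\tfrac r2(1-\cos\vartheta),\qquad0\le r\le\tfrac13 .
\end{equation}

The function $f$ satisfies $z=2-(2+f)e^{-f}$ and $f'=e^f/(1+f)$. On $[0,1/3]$, the derivative
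$f'$ is increasing and lies in $[1,1.09]$. For $g\ge4$ we have $n/M\le1/3$, so there is a unique
$r\in(0,1/3]$ with $rf'(r)=n/M$. At this point
\[
f(r)=\lambda,\qquad\frac nr=\frac{Me^\lambda}{1+\lambda},\qquad
\sigma:=1+\frac{rf''(r)}{f'(r)}=1+\frac{n\lambda}{M(1+\lambda)}.
\]
On the circle $|z|=r$ we have $|1/(1+f)|\le2$. Lemma~\ref{lm:resum}, Remark~\ref{rm:Q}, and
Cauchy's formula give
\[
\frac{(-1)^n\co(\Mb_{g,n})}{n!\,\chi_{g,0}}
=\frac{e^{M\lambda}}{2\pi r^n}\int_{-\pi}^{\pi}
e^{M(f(re^{i\vartheta})-\lambda)-in\vartheta}
\Bigl(e^{-2\pi^2/(1+f(re^{i\vartheta}))}+O(1/g)\Bigr)d\vartheta .
\]
The first exponent in the integrand equals $-n\sigma\vartheta^2/2+O(n|\vartheta|^3)$. Since
$Mr\ge n/2$, its real part is at most $-\frac n4(1-\cos\vartheta)$ by \eqref{decay}. Rescaling
$\vartheta$ by $\sqrt n$ and using dominated convergence, we find that the integral is
asymptotic to $\sqrt{2\pi/(n\sigma)}\,e^{-2\pi^2/(1+\lambda)}$. Stirling's formula for $n!$ now
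gives \eqref{uniform}.
\end{proof}

\section{Discrete volumes of compactified moduli spaces}\label{s:volumes}
\setcounter{equation}{0}

For even perimeters $P_1,\dots,P_n$, the discrete volume $N_{g,n}$ is a polynomial in the
$P_i^2$. We use the same symbol for this polynomial. Norbury \cite{No1,No2} proved that
\begin{equation}\label{open}
N_{g,n}(0,\dots,0)=\chi_{g,n},\qquad
N_{g,n+1}(2,0,\dots,0)-N_{g,n+1}(0,\dots,0)=(2g-2+n)\chi_{g,n}.
\end{equation}
The second identity is a special case of his dilaton equation. For $n=0$ it follows from
$N_{g,1}(2)=0$. Do and Norbury \cite{DN} showed that the lattice point count of $\Mb_{g,n}$ is
\begin{equation}\label{closed}
\Nb_{g,n}(P_1,\dots,P_n)=\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_vN_{g_v,n_v}(P_{I_v},0,\dots,0).
\end{equation}
Here $I_v$ is the set of legs at the vertex $v$, and the zeros correspond to the ends of edges.
For example, $N_{1,1}=(P^2-4)/48$ and $\Nb_{1,1}=(P^2+20)/48$.

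\begin{theorem}\label{th:DN}
For every sufficiently large $g$ and every $n$ with $1\le n\le g/2$, the polynomial that
represents $\Nb_{g,n}$ at even perimeters has a negative coefficient. If $g+n$ is even, its
constant term is negative. If $g+n$ is odd, the coefficient of some $P_1^{2d}$ with $d\ge1$ is
negative.
\end{theorem}

\begin{proof}
By \eqref{open} and \eqref{closed}, the constant term is $\co(\Mb_{g,n})$. For even $g+n$, it
is negative by Theorem~\ref{th:uniform}.

For odd $g+n$, we use the identity
\begin{equation}\label{dilaton}
\Nb_{g,n}(2,0,\dots,0)-\Nb_{g,n}(0,\dots,0)=(2g-3+n)\,\co(\Mb_{g,n-1}).
\end{equation}
To prove it, consider in \eqref{closed} the vertex that carries the first leg. If this vertex
has type $(0,3)$, the graph contributes nothing to the difference, because $N_{0,3}=1$.
Otherwise, deleting the leg produces a stable graph of type $(g,n-1)$ with a distinguished
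vertex. By \eqref{open}, the contribution is the weight of this graph in \eqref{Q} at
$\kappa=1$, multiplied by the level of that vertex. The levels add up to $2g-3+n$, which proves
\eqref{dilaton}.

The right-hand side of \eqref{dilaton} is negative by Theorem~\ref{th:uniform}. The left-hand
side is the sum over $d\ge1$ of $4^d$ times the coefficient of $P_1^{2d}$.
\end{proof}

\section{The Betti numbers of $\Mb_g$}\label{s:betti}

\subsection{The middle degree}

We write $b_k=\dim H^k$. The coarse space of $\Mb_{g,n}$ is projective and has only quotient
singularities, so its rational cohomology satisfies Poincar\'e duality and the hard Lefschetz
theorem. Let $d=3g-3+n$. Then $b_k\le b_{k+2}$ whenever $k+2\le d$, and $b_k\le b_d$ whenever
$k\equiv d\pmod2$.

By Theorem~\ref{th:fixed}, the sign of $\ct(\Mb_{g,n})$ for fixed $n$ and large $g$ is exactly
$(-1)^d$. Consequently $|\ct|\le\sum_{k\equiv d}b_k\le(d+1)b_d$. Stirling's formula and the
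inequality $\pi e<9$ give the following corollary.

\begin{corollary}\label{cor:middle}
For fixed $n$ and $g\to\infty$,
\[
b_{3g-3+n}(\Mb_{g,n})\ge\bigl(e^{-2\pi^2}-o(1)\bigr)\frac{|\chi_{g,n}|}{3g}.
\]
In particular, $b_{3g-3}(\Mb_g)\ge(g/9)^{2g}$ for all large $g$.
\end{corollary}

\subsection{Transferring classes to higher genus}

We reach the other degrees by pushing these classes forward from the boundary.

\begin{lemma}\label{lm:transfer}
Let $h\ge2$, $q\ge1$, and $k\ge1$. Then
\[
b_{k+2}(\Mb_{h+q})\ge b_k(\Mb_h)-b_k(\Mb_{h-q,1}),
\]
where the last term is omitted if $q\ge h$.
\end{lemma}

\begin{proof}
Let $\gl\colon\Mb_{h,1}\times\Mb_{q,1}\to\Mb_{h+q}$ be the gluing map, and let
$\pi\colon\Mb_{h,1}\to\Mb_h$ be the forgetful map. For $\alpha\in H^k(\Mb_h)$, put
\[
T\alpha=\gl_*(\pi^*\alpha\otimes1)\in H^{k+2}(\Mb_{h+q}).
\]
Fix a smooth pointed curve $D$ of genus $q$. We compute the restriction of $\gl^*T\alpha$ to
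$\Mb_{h,1}\times\{D\}$ by the excess intersection formula \cite[Appendix A]{GP}. This formula
has one term for each component of the fibre product of $\gl$ with itself. That is, we choose
two nodes, each separating a side of genus $h$ from a side of genus $q$.

If the nodes and their sides coincide, the term restricts to $-\psi\,\pi^*\alpha$. If the nodes
coincide and the sides are exchanged, then $h=q$ and $\pi^*\alpha$ lies on the second factor.
This term restricts to zero because $k\ge1$.

If the nodes are distinct, the second one cannot lie on the smooth curve $D$. It therefore cuts
the pointed curve of genus $h$ into a part $\Sigma'$ containing the marked point and a part
$\Sigma''$. By stability, $\Sigma''$ has genus less than $h$, so it must be the side of genus
$q$. Thus this case occurs only for $q<h$, and the side of genus $h$ is $\Sigma'\cup D$. The
corresponding term is obtained by a pullback and a pushforward from $\eta^*\alpha$, where
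$\eta\colon\Mb_{h-q,1}\to\Mb_h$ glues $D$ to the marked point.

Hence, for $\alpha\in\ker\eta^*$ (for every $\alpha$ if $q\ge h$), the restriction equals
$-\psi\,\pi^*\alpha$. Its pushforward under $\pi$ is $-(2h-2)\alpha$, so $T$ is injective on
this subspace.
\end{proof}

\begin{theorem}\label{th:betti}
There are absolute constants $c>0$ and $k_0$ such that
\[
b_k(\Mb_g)=b_{6g-6-k}(\Mb_g)\ge(ck)^{2k/3}\qquad\text{whenever }k_0\le k\le3g-3 .
\]
\end{theorem}

\begin{proof}
Let $C\ge1$ be the constant in Lemma~\ref{lm:upper}(i), and put $A=\log(18C)$. If
$Ah/\log h\le q<h$, then $h^{2q}\ge(18C)^{2h}$, and therefore
\[
\dim H^*(\Mb_{h-q,1})\le(Ch)^{2h-2q}\le(h/18)^{2h}\le\tfrac12(h/9)^{2h}.
\]
By Corollary~\ref{cor:middle} and Lemma~\ref{lm:transfer}, for all large $h$ we thus have
\begin{equation}\label{step}
b_{3h-1}(\Mb_g)\ge\tfrac12(h/9)^{2h}\qquad\text{whenever }g-h\ge Ah/\log h .
\end{equation}
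Given a large $k\le3g-3$, let $h$ be the largest integer with $h\le k/3-Ak/\log k$ and
$h\equiv k+1\pmod2$. Then $g-h\ge Ak/\log k\ge Ah/\log h$, so \eqref{step} applies. Moreover,
$3h-1\le k$ and $3h-1\equiv k\pmod 2$, so the hard Lefschetz theorem gives
$b_k(\Mb_g)\ge b_{3h-1}(\Mb_g)$. Finally, $2h\log(h/9)=\frac23k\log k-O(k)$.
\end{proof}

Comparing this theorem with the two bounds of Lemma~\ref{lm:upper}, we obtain our last
statement.

\begin{corollary}\label{cor:final}
{\rm(i)} If $k=3g+O(g/\log g)$, of either parity, then $\log b_k(\Mb_g)=2g\log g+O(g)$.

{\rm(ii)} For each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for large $g$
and $\varepsilon g\le k\le3g-3$,
\[
\frac{\dim RH^k(\Mb_g)}{\dim H^k(\Mb_g)}\le C_\varepsilon^{\,g}\,g^{-k/6}.
\]
In particular, this ratio tends to zero uniformly in this range of degrees.
\end{corollary}

\subsection*{Conclusion}

Compactifying $\M_{g,n}$ changes its Euler characteristic in large genus only by the factor
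$e^{-2\pi^2}$. The alternating signs of the Bernoulli numbers therefore survive, and they
rule out positivity of the discrete volumes $\Nb_{g,n}$. We have not computed the thresholds
$g_0$ and $k_0$, so the first genus in which positivity fails remains to be found. Our results
also leave open the sign of $\co(\Mb_{g,n})$ for $n>g/2$ as $g\to\infty$, and whether the
exponent $2/3$ in Theorem~\ref{th:betti} is sharp when $k/g$ tends to a limit in $(0,3)$.

\end{document}
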